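# Hodge structures on characteristic cohomology: a proof of Griffiths' conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Griffiths conjectured that the characteristic cohomology of a compact quotient of a period domain carries a natural pure Hodge structure in low degrees. We prove this for every Mumford–Tate domain with bracket-generating horizontal distribution, in an explicit range of degrees. Apart from a few cases of small rank, we show that the range is optimal for the period domains of weight two and for those of Calabi–Yau threefolds. We also find the first degree in which the characteristic Laplacian fails to be maximally hypoelliptic, and we prove that the Frölicher spectral sequence of these non-Kähler manifolds degenerates at $E_2$.

## 1. Introduction

### 1.1 The problem

Let $X$ be a compact complex manifold and $W\subset TX$ a holomorphic subbundle. Let $A$ be the algebra of smooth complex forms, and $J$ the differential ideal generated by the 1-forms vanishing on $W\oplus\overline W$. The quotient $Q=A/J$ is a double complex, and its cohomology $H^m_J(X)$ is the *characteristic cohomology*. Let $H^{p,q}_J\subset H_J^{p+q}(X)$ be the space of classes of closed elements of $Q^{p,q}$, so that $\overline{H_J^{p,q}}=H_J^{q,p}$. A Hermitian metric defines the *characteristic Laplacian* $\Delta_Q=d_Qd_Q^*+d_Q^*d_Q$. We write $\mathcal I\subset\Omega_X^\bullet$ for the holomorphic differential ideal generated by $W^\perp$, and put $\mathcal Q^p=\Omega^p/\mathcal I^p$.

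The main example is the following. Let $G$ be a connected linear semisimple Lie group with complexified Lie algebra $\mathfrak g$. Let $\mathsf E\in i\operatorname{Lie}G$ define an integer grading $\mathfrak g=\bigoplus\mathfrak g_k$ such that $\mathfrak k=\mathfrak g_{\rm even}$ and $\mathfrak p=\mathfrak g_{\rm odd}$ form a Cartan decomposition. The centralizer $V$ of $\mathsf E$ is compact, and $D=G/V$ is a *Mumford–Tate domain*, with holomorphic tangent space $\bigoplus_{k<0}\mathfrak g_k$. Period domains are special cases. Griffiths transversality is the distribution $W$ defined by $\mathfrak g_{-1}$.

Throughout, $W$ is bracket-generating and $W\ne TD$. (If $W=TD$, classical Hodge theory applies.) The group $\Gamma\subset G$ is discrete and cocompact, and acts freely on $D$.

**Conjecture** (Griffiths; see [GGK1, §III] and [DM, Conjecture 0.1]). *For $m\le m_0$, where $m_0$ is an integer determined by the differential system, $H^m_J(\Gamma\backslash D)$ carries a natural pure real Hodge structure of weight $m$.*

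The conjecture does not specify $m_0$, so finding it is part of the problem.

### 1.2 Previous results

Put $W^1=W$ and $W^{k+1}=W^k+[W,W^k]$. Call $(X,W)$ *regular* if the $W^k$ are subbundles that exhaust $TX$, and $\mathcal I$ is a subbundle. This holds for $\Gamma\backslash D$. Each point then has a graded nilpotent Lie algebra $\mathfrak m_x=\bigoplus W^k_x/W_x^{k-1}$, whose cohomology is graded by weight. Let $\nu\geq1$ be the largest integer such that $H^p(\mathfrak m_x)$ is purely of weight $p$ for all $p\le\nu$ and all $x$.

- Robles computed the $G$-invariant characteristic cohomology [Ro1]; see also [CGG]. She introduced $\nu$ and proved that characteristic and de Rham cohomology agree in degrees $m<\nu$ [Ro2]. In those degrees, hypoellipticity of $\Delta_Q$ can be read off from the Rumin complex [Ru, DH].
- Carlson and Toledo proved that $\Gamma\backslash D$ is not Kähler [CT]. So the comparison with de Rham cohomology does not supply a Hodge structure.
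- Daniel and Ma [DM] showed that $\Delta_Q$ never preserves the bigrading, and that it is not hypoelliptic in degree 2 on certain contact threefolds. They concluded that the conjecture needs a different approach.

To my knowledge the conjecture has remained open.

### 1.3 New results

Write $\mathfrak k=\mathfrak k_0\oplus\mathfrak k_1$ as a sum of ideals, where $\mathfrak k_1$ is the sum of the simple ideals not contained in $\mathfrak g_0$. Then $\mathfrak k_0\subset\mathfrak g_0$. Let $T\subset V$ be a maximal torus and $\mathfrak h=i\operatorname{Lie}T$. For $\xi\in\mathfrak h$, let $R(\xi)$ be the number of noncompact roots that are positive on $\xi$. Put
$$\mu=\min\{R(\xi):\xi\in\mathfrak h,\ \xi\notin\mathfrak k_0\},\qquad m_0=\min(\mu,2\nu)-1 .$$
These numbers do not depend on $\Gamma$. We show that $\mu\ge\nu$, so the range $m\le m_0$ always contains Robles' range.

**Theorem A.** *Let $X=\Gamma\backslash D$ and $m\le m_0$.*

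1. *$H^m_J(X)$ is a quotient of $H^m(X,\mathbb C)$, and $H^m_J(X)=\bigoplus_{p+q=m}H^{p,q}_J$.*
2. *For any $G$-invariant Hermitian metric, each class has a unique harmonic representative in $Q^m$. It is independent of the metric, and its $(p,q)$-components are harmonic.*
3. *For $p+q=m$ we have $H^{p,q}_J\cong H^q(X,\mathcal Q^p)$ whenever $q<\nu$, and in particular whenever $q\le p$.*
4. *If $\mathfrak k$ has no centre, then $H^{p,q}_J=0$ for $p+q=m$ and $p\neq q$.*

This proves the conjecture. The summands are defined by the type of forms, so they are compatible with products, coverings and period maps. In particular, let $f:Y\to X$ be a period map from a compact Kähler manifold. Then $f^*H^m(X,\mathbb Q)$ is a Hodge substructure of $H^m(Y,\mathbb Q)$ for $m\le m_0$. In case 4 it consists of Hodge classes.

**Theorem B.** *Let $D$ be a period domain of weight $n\ge2$ with all $h^{p,n-p}>0$, and with $h^{2,0}\ge2$ if $n=2$. Then $\nu=\min_{0<p<n}h^{p,n-p}$, and $m_0$ is given by the table.*

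| $n$ | $m_0+1$ |
|---|---|
| $2$ | $h^{1,1}$ |
| $3$ | $\min(h^{3,0}+h^{2,1},\ 2h^{2,1})$ |
| $4$ | $\min(2h^{4,0}+h^{2,2},\ 2h^{3,1},\ 2h^{2,2})$ |
| $\ge5$ | $2\nu$ |

*If $m_0+1<2\nu$ and $\sum h^{p,n-p}\ge7$, there is a $\Gamma$ for which $H^{m_0+1}_J(\Gamma\backslash D)$ is not spanned by the spaces $H^{p,q}_J$.*

The inequality $m_0+1<2\nu$ holds in weight 2, and in weight 3 when $h^{3,0}<h^{2,1}$. For the period domain of quintic threefolds, the optimal bound is therefore $m_0=101$.

**Theorem C.** *Let $(X,W)$ be compact and regular, with any Hermitian metric. In every degree $m<2\nu$, the operator $\Delta_Q$ satisfies the Rockland condition. Hence it is hypoelliptic, its kernel $\mathcal H^m$ is finite-dimensional, and*
$$Q^m=\mathcal H^m\oplus d_QQ^{m-1}\oplus d_Q^*Q^{m+1},\qquad \mathcal H^m\cong H^m_J(X).$$
*For $X=\Gamma\backslash D$, the Rockland condition fails in degree $2\nu$ for every metric.*

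The Rockland condition, recalled in §4, is equivalent to maximal hypoellipticity [AMY]. Theorem C proves [DM, Conjecture 1.3] below degree $2\nu$. The complex counterexample of [DM] lies exactly at the threshold, with $\nu=1$.

The proof of Theorem A uses a result that holds in all degrees. The irreducible homogeneous bundles $\mathcal U_w$, $w\in\mathscr W^1$, are defined in §3.

**Theorem D.** *The Frölicher spectral sequence of $X=\Gamma\backslash D$ degenerates at $E_2$, and*
$$E_\infty^{p,q}\cong\bigoplus_{w\in\mathscr W^1,\ \ell(w)=p}H^q(X,\mathcal U_w).$$

For Hermitian symmetric $D$ this decomposition is classical [Fa].

We make no claim about Hodge structures in degrees $m\ge2\nu$, or about noncompact quotients.

**Method.** A Mayer–Vietoris sequence reduces characteristic cohomology in degrees $m<2\nu$ to coherent cohomology. This we compute one automorphic representation at a time. In degrees $m\le m_0$, the only representations that survive are ones on which $d_Q$ vanishes identically, so no Kähler identity is needed.

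The weight filtration in §2 follows Rumin and Robles. The computation in §5 adapts Schmid's argument for discrete series [Sch]. Proposition 5 is close in spirit to Kobayashi's discrete decomposability [Kob], and to the results of Semmelmann and Weingart on quaternionic Kähler manifolds [SW].

## 2. A Mayer–Vietoris sequence

Let $(X,W)$ be regular. Let $J'\subset A$ be the differential ideal generated by the sections of $W^\perp\subset\Omega^1$, and let $J''=\overline{J'}$. Then $J=J'+J''$. In bidegree $(p,q)$, the complexes $J'\cap J''$, $A/J'$ and $Q$ consist of the smooth sections of
$$\mathcal I^p\otimes\overline{\mathcal I^q},\qquad \mathcal Q^p\otimes\overline{\Omega^q},\qquad \mathcal Q^p\otimes\overline{\mathcal Q^q}$$
respectively. The columns of $A/J'$ are thus the Dolbeault complexes of the bundles $\mathcal Q^p$.

**Lemma 1.** *(a) The kernel of $(A/J')^{p,\bullet}\to Q^{p,\bullet}$ is $\bar\partial$-exact in degrees $q\le\nu$.*

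*(b) For $m<2\nu$ there is an exact sequence*
$$\begin{aligned}H^m(A)&\to H^m(A/J')\oplus H^m(A/J'')\to H^m(Q)\\ &\to H^{m+1}(A)\to H^{m+1}(A/J')\oplus H^{m+1}(A/J'').\end{aligned}\tag{1}$$

*Proof.* Fix $x$ and write $\mathfrak m=\mathfrak m_x$. Let $\delta$ be the differential of $\Lambda\mathfrak m^*$, and $I$ the differential ideal generated by the $\mathfrak m_k^*$ with $k\ge2$. In weight $k$, the complex $\Lambda\mathfrak m^*$ lives in degrees $\le k$. There $I$ consists of all cochains of degree $<k$ and the coboundaries of degree $k$. So $H^p(I)$ is the part of $H^p(\mathfrak m)$ of weight $>p$, and it vanishes for $p\le\nu$.

Filter forms by weight, giving weight $\ge k$ to a $(1,0)$-form that vanishes on $W^{k-1}$, and likewise to its conjugate. The graded bundle of $\mathcal I$ has fibre $I$. The operator $d$ preserves this finite filtration. Since $df$ has weight $\ge1$ for every function $f$, the operator induced on the graded bundle is the pointwise operator $\delta\otimes1\pm1\otimes\bar\delta$.

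A complex of vector bundles that is fibrewise exact in some degree is exact on smooth sections in that degree. So exactness can be checked on the graded fibres.

For (a), filter by antiholomorphic weight alone. The graded fibre is $\mathcal Q^p_x\otimes\bar I$, which is exact in degrees $\le\nu$.

For (b), the graded fibre of $J'\cap J''$ is $I\otimes\bar I$. By the Künneth formula it is exact in degrees $\le2\nu+1$. Hence $H^k(A)\cong H^k(A/(J'\cap J''))$ for $k\le2\nu$. Now take the long exact sequence of
$$0\to A/(J'\cap J'')\to A/J'\oplus A/J''\to Q\to0.\qquad\square$$

## 3. Roots

The *degree* of a root $\alpha$ is $\alpha(\mathsf E)$. Choose a positive system $\Phi^+$ containing all roots of positive degree, and let $\rho$ be its half-sum. Put $\mathfrak n=\bigoplus_{k>0}\mathfrak g_k$. Then $\mathfrak m=\bar{\mathfrak n}$ and $\mathfrak m^*\cong\mathfrak n$.

Write $\langle S\rangle$ for the sum of a set $S$ of roots. For $w$ in the Weyl group put $\Phi_w=\Phi^+\cap w(-\Phi^+)$. Let $\mathscr W^1$ be the set of $w$ for which all roots in $\Phi_w$ have positive degree. Call $w$ *horizontal* if they all have degree 1. We use the following results of Kostant [Kos].

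- A subset $S\subset\Phi^+$ satisfies $\langle S\rangle=\rho-w\rho$ if and only if $S=\Phi_w$.
- For $w\in\mathscr W^1$, the irreducible $V$-module $U_w$ of lowest weight $\rho-w\rho$ occurs exactly once in $\Lambda\mathfrak n$, in degree $\ell(w)$.
- $H^p(\mathfrak m)=\bigoplus_{w\in\mathscr W^1,\ \ell(w)=p}U_w$.

Let $\mathcal U_w$ be the homogeneous holomorphic bundle with fibre $U_w$. Then $\mathcal Q^p$ is the sum of the $\mathcal U_w$ with $w$ horizontal of length $p$. Also $\nu+1$ is the least length of a non-horizontal $w\in\mathscr W^1$.

For $x\in\mathfrak h$, let $N(x)$ be the set of roots of positive degree that are negative on $x$. Adding a small regular dominant element makes $x$ regular and does not change $N(x)$. After conjugating by the Weyl group of $V$, we then have $N(x)=\Phi_w$ for some $w\in\mathscr W^1$. Therefore
$$\text{if }N(x)\text{ contains a root of degree}\ge2,\text{ then }|N(x)|\ge\nu+1.\tag{2}$$

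**Lemma 2.** *(a) If $N(\xi)$ contains a root of degree $\ge2$, it contains at least $\nu$ roots of degree 1.*

*(b) $\mu\ge\nu$.*

*(c) There are a root $\gamma$ of degree 2 and a set $B$ of $\nu$ roots of degree 1 with the following properties. No two elements of $B$ add up to a root. Every expression of $\gamma$ as a sum of two roots of degree 1 uses an element of $B$.*

*Proof.* (a) Choose $\mathsf E'$ near $\mathsf E$ such that $N(\mathsf E')=\emptyset$ and the ratios $\alpha(\mathsf E')/\alpha(\xi)$, for $\alpha\in N(\xi)$, are distinct. As $t$ increases from $0$ to $\infty$, the set $N(\mathsf E'+t\xi)$ grows from $\emptyset$ to $N(\xi)$, one root at a time. Apply (2) just after the first root of degree $\ge2$ has entered.

(b) Let $\xi\notin\mathfrak k_0$. It has a nonzero component in a simple ideal $\mathfrak s\subset\mathfrak k_1$, and $\mathfrak s$ has a root $\gamma$ of degree $\ge2$. The Weyl orbit of this component spans the Cartan subspace of $\mathfrak s$ and sums to zero. So $\gamma$ is negative on some conjugate $\xi'$ of $\xi$ under the Weyl group $\mathscr W_K$ of $\mathfrak k$. Roots of degree 1 are noncompact, so (a) gives $R(\xi)=R(-\xi')\ge\nu$.

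(c) Take a non-horizontal $w\in\mathscr W^1$ of length $\nu+1$, and $x$ with $N(x)=\Phi_w$. The proof of (a) shows that $\Phi_w=B\cup\{\gamma'\}$, where $\gamma'$ has degree $\ge2$, and $B=N(x')$ for some $x'$ consists of $\nu$ roots of degree 1. A root that is a sum of two elements of $B$ would lie in $N(x')$, so there is none.

Let $\mathfrak c\subset\mathfrak n$ be the ideal spanned by the root spaces not in $B$. The root $\gamma'$ is not a sum of two roots of $\mathfrak c$, since both would be nonnegative on $x$. So the ideal $[\mathfrak c,\mathfrak c]$ of $\mathfrak n$ does not contain $\bigoplus_{k\ge2}\mathfrak g_k$. By bracket generation it does not contain $\mathfrak g_2$. Take for $\gamma$ a root of $\mathfrak g_2$ that it misses. $\square$

## 4. Proof of Theorem C

Fix $x$. Let $\sigma$ be a nontrivial irreducible unitary representation of the simply connected group with Lie algebra $\mathfrak m=\mathfrak m_x$. Its smooth vectors $\sigma^\infty$ form a module over the complexification $\mathfrak m\oplus\bar{\mathfrak m}$. The Chevalley–Eilenberg complex
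$$A_\sigma=\sigma^\infty\otimes\Lambda\mathfrak m^*\otimes\Lambda\bar{\mathfrak m}^*$$
has subcomplexes $J'$ and $J''$, defined by $I$ and $\bar I$. The quotient by their sum is $Q_\sigma=\sigma^\infty\otimes\mathcal Q_x\otimes\overline{\mathcal Q}_x$.

The operator $d_Q$ differentiates only along $W\oplus\overline W$. Its Heisenberg symbol in $\sigma$ is the differential $d_\sigma$ of $Q_\sigma$. The *Rockland condition* in degree $m$ says that $\Delta_\sigma=d_\sigma d_\sigma^*+d_\sigma^*d_\sigma$ is injective on $Q_\sigma^m$ for all $x$ and $\sigma$.

By [DH, Theorem A], an operator satisfying this condition has a left parametrix in the Heisenberg calculus. For the formally self-adjoint operator $\Delta_Q$ on compact $X$, this gives hypoellipticity, a finite-dimensional kernel, and $Q^m=\ker\Delta_Q\oplus\operatorname{im}\Delta_Q$. The stated decomposition follows.

**Degrees $m<2\nu$.** It suffices to prove $H^m(Q_\sigma)=0$, since an element of $\ker\Delta_\sigma$ is closed and orthogonal to the exact elements.

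Let $k$ be maximal such that $\sigma$ is nontrivial on $\mathfrak m_k$. By Schur's lemma, some $Z\in\mathfrak m_k$ acts on $\sigma^\infty$ by a nonzero scalar. On the complex $\sigma^\infty\otimes\Lambda\mathfrak m^*$, the action of $Z$ is this scalar plus a nilpotent operator, so it is invertible. It is also null-homotopic, by Cartan's formula. So this complex is acyclic, and the same holds for $\bar{\mathfrak m}$.

Hence $A_\sigma$ and $A_\sigma/J'$ have exact columns, and $A_\sigma/J''$ has exact rows. The proof of Lemma 1 applies unchanged to $A_\sigma$, and (1) gives $H^m(Q_\sigma)=0$.

**Degree $2\nu$, for $X=\Gamma\backslash D$.** Let $Z_\alpha\in\mathfrak m$ be a root vector for $-\alpha$, and let $e^\alpha$ be the dual basis. Take $\gamma$ and $B$ as in Lemma 2(c). Then
$$\delta e^\gamma=\sum_{i=1}^r c_i\,e^{\alpha_i}\wedge e^{\beta_i},\qquad c_i\neq0,\quad\alpha_i\in B,\quad1\le r\le\nu,$$
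where the $2r$ roots $\alpha_i,\beta_i$ are distinct and of degree 1.

The forms $e^{\alpha_i},e^{\beta_i},e^\gamma$ map $\mathfrak m$ onto a complex Heisenberg algebra. The subalgebra $\mathfrak a=\operatorname{span}(Z_{\alpha_i})$ is abelian and maps onto a Lagrangian subspace. Let $\sigma$ be a Schrödinger representation on $L^2(\mathfrak a)$ in which $\mathfrak a$ acts by translations. Then $\sigma^\infty$ is the Schwartz space.

Put $\omega=e^{\alpha_1}\wedge\dots\wedge e^{\alpha_r}$ and $u=f\,\omega\wedge\bar\omega$, where $f\in\sigma^\infty$ and $\int f\neq0$. Each $e^{\beta_j}\wedge\omega$ is a multiple of $\delta e^\gamma\wedge\bigwedge_{i\ne j}e^{\alpha_i}$, so it lies in $I$. Hence $d_\sigma u=0$.

Restriction to $\mathfrak a$ is a chain map from $Q_\sigma$ to the Schwartz de Rham complex of $\mathfrak a$. It sends $u$ to a top form with nonzero integral. So $H^{2r}(Q_\sigma)\ne0$, and $r=\nu$ by the first part.

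Suppose that the Rockland condition held in degree $2\nu$. The operator $\Delta_\sigma$ is quadratic in the position and momentum operators. Its principal symbol at a nonzero point of phase space is $\Delta_\chi$ for a nontrivial character $\chi$, and so is invertible. Thus $\Delta_\sigma$ is globally elliptic, formally self-adjoint and injective. It is therefore bijective on Schwartz sections [Sh, §25].

Write $u=\Delta_\sigma v$. Then $d_\sigma d_\sigma^*d_\sigma v=0$, so $d_\sigma^*d_\sigma v=0$, and $u$ is exact. This is a contradiction. $\square$

## 5. Coherent cohomology and the proof of Theorem D

From now on $X=\Gamma\backslash D$, so that
$$A=\big(C^\infty(\Gamma\backslash G)\otimes\Lambda(\mathfrak g/\mathfrak g_0)^*\big)^V.$$
If $M\subset L^2(\Gamma\backslash G)$ is a closed invariant subspace, its smooth vectors define direct summands $A(M)$, $J'(M)$, $Q(M)$, and so on, of our double complexes. Lemma 1 holds for these summands. Fix a decomposition of $L^2(\Gamma\backslash G)$ into irreducible subspaces $\pi$. Each isomorphism class occurs finitely often.

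A finite-dimensional $(\mathfrak g_0+\mathfrak n,V)$-module $U$ defines a holomorphic bundle $\mathcal U$ on $X$. For example, $\Lambda^p\mathfrak n$ gives $\Omega^p$. We use the standard formula [Sch, §3; Wi; GGK2]
$$H^q(X,\mathcal U)=\bigoplus_\pi H^q(\pi,U),\qquad H^q(\pi,U):=H^q(\mathfrak n,\pi_K\otimes U)^V,\tag{3}$$
where $\pi_K$ is the module of $K$-finite vectors. The sum is finite because the Dolbeault harmonic space is finite-dimensional. Smooth vectors may be replaced by $K$-finite ones because only finitely many $K$-types contribute to the Hochschild–Serre spectral sequence for $\mathfrak n\cap\mathfrak k$.

Let $\mathfrak n_+$ be the sum of all positive root spaces. If $U$ is irreducible with lowest weight $-\lambda$, Kostant's theorem for $\mathfrak g_0$ gives
$$H^q(\pi,U)=H^q(\mathfrak n_+,\pi_K)_\lambda .\tag{4}$$
By Casselman–Osborne [CO], this vanishes unless $\pi$ has infinitesimal character $\lambda+\rho$. So $H^q(\pi,U_w)=0$ unless $\pi$ has infinitesimal character $\rho$. For such $\pi$, the $U_w$ are the only irreducible modules that can have cohomology.

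Let $\Phi_c^+$ and $\Phi^+_n$ be the compact and noncompact positive roots, with half-sums $\rho_c$ and $\rho_n$. By Salamanca-Riba [SR], every irreducible unitary representation with infinitesimal character $\rho$ is a Vogan–Zuckerman module $\pi_\xi=A_{\mathfrak q(\xi)}$, for some $\xi\in\mathfrak h$ dominant for $\Phi_c^+$.

Let $\tau_\xi$ be the sum of the noncompact roots positive on $\xi$. By [VZ], the $K$-type of highest weight $\tau_\xi$ occurs once in $\pi_\xi$. The highest weight $\tau$ of any other $K$-type is obtained by adding such roots to $\tau_\xi$. In particular,
$$\tau(\xi)>\tau_\xi(\xi)=\sum_{\alpha\in\Phi_n^+}|\alpha(\xi)|\qquad(\tau\neq\tau_\xi).\tag{5}$$
The complex conjugate of $\pi_\xi$ is $\pi_{\xi^*}$, where $\xi^*$ is the dominant $\mathscr W_K$-conjugate of $-\xi$. Put
$$R=R(\xi)=R(\xi^*),\qquad a=|N(\xi)|,\qquad b=|N(\xi^*)|.$$

**Proposition 3.** *Let $\pi\cong\pi_\xi$.*

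*(a) $H^q(\pi,U_w)=0$ unless $\ell(w)+q\in R+2\mathbb Z_{\ge0}$.*

*(b) Exactly one of the groups with $\ell(w)+q=R$ is nonzero. It has dimension one, and $\ell(w)=a$.*

*(c) $a+b\le R$.*

*Proof.* Compute (4), with $\lambda=w\rho-\rho$, by the Hochschild–Serre spectral sequence for $\mathfrak n_+\cap\mathfrak k$. Then filter $\Lambda(\mathfrak n_+\cap\mathfrak p)^*$ by weights. The resulting spectral sequences start from the weight $\lambda$ part of
$$H^\bullet(\mathfrak n_+\cap\mathfrak k,\pi_K)\otimes\Lambda(\mathfrak n_+\cap\mathfrak p)^*.$$
By Kostant's theorem for $\mathfrak k$, this has a basis indexed by triples $(\tau,s,S)$. Here $\tau$ is a $K$-type of $\pi$, counted with multiplicity, $s\in\mathscr W_K$, and $S\subset\Phi_n^+$, subject to
$$s(\tau+\rho_c)+\rho_n-\langle S\rangle=w\rho.\tag{6}$$
The degree of the triple is $q=\ell_K(s)+|S|$.

Evaluate (6) on $\eta=s\xi$. We have
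$$\begin{aligned}s(\tau+\rho_c)(\eta)&\ge\sum_{\Phi_n^+}|\alpha(\xi)|+\tfrac12\sum_{\Phi_c^+}|\alpha(\xi)|,\\ (\rho_n-\langle S\rangle)(\eta)&\ge-\tfrac12\sum_{\Phi_n^+}|\alpha(\xi)|,\\ w\rho(\eta)&\le\tfrac12\sum_{\Phi^+}|\alpha(\xi)|.\end{aligned}$$
So all three are equalities. The first gives $\tau=\tau_\xi$, by (5). Put $S_\pm=\{\alpha\in\Phi_n^+:\pm\alpha(\eta)>0\}$, so that $|S_+|+|S_-|=R$. The second equality gives $S=S_+\sqcup S_0$, where the roots in $S_0$ vanish on $\eta$.

Now $s\tau_\xi=\langle S_+\rangle-\langle S_-\rangle$. Also $s\rho_c=\rho_c-\langle C\rangle$, where $C\subset\Phi_c^+$ has $\ell_K(s)$ elements. So (6) reads
$$\rho-w\rho=\langle C\sqcup S_-\sqcup S_0\rangle .$$
Hence $\Phi_w=C\sqcup S_-\sqcup S_0$, and
$$\ell(w)+q=R+2\big(\ell_K(s)+|S_0|\big).$$
This proves (a). It also shows that the spectral sequences degenerate, by parity.

The value $R$ occurs only for $s=1$ and $S_0=\emptyset$. In that case $S_-=N(\xi)$ is the set of all positive roots negative on $\xi$. It equals $\Phi_w$ for exactly one $w\in\mathscr W^1$, and (6) holds for this $w$. This proves (b).

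For (c), let $\mathfrak u\subset\mathfrak p$ be the sum of the noncompact root spaces positive on $\xi$. Both $\mathfrak u$ and $\mathfrak n$ are stable under the Borel subgroup $B_K\subset K_{\mathbb C}$. The function $k\mapsto\dim(\mathfrak n\cap k\mathfrak u)$ on $K_{\mathbb C}/B_K$ is $B_K$-invariant and upper semicontinuous. The base point lies in the closure of every $B_K$-orbit, so the function is maximal there. Its value at the base point is $R-a$, and its value at the longest element of $\mathscr W_K$ is $b$. $\square$

**Proof of Theorem D.** Suppose first that $\pi\cong\pi_\xi$, and take a composition series of $\Lambda^p\mathfrak n$. Only the factors $U_w$ with $\ell(w)=p$ contribute, and each occurs once. By Proposition 3(a), all their cohomology lies in total degrees of one parity. Hence
$$E_1^{p,q}(\pi)\cong\bigoplus_{\ell(w)=p}H^q(\pi,U_w),$$
and all later differentials vanish.

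Now suppose that the infinitesimal character of $\pi$ is not $\rho$. Then all $H^q(\pi,U_w)$ vanish, and we must show $E_2(\pi)=0$. Let $U(\mathfrak g)$ act on forms on $D$ by Lie derivatives $L$. There is a central element $z$ without constant term such that $L_z$ acts on $A(\pi)$ by a nonzero scalar.

By complete reducibility, $z=\sum Y_ju_j$ for some $G$-invariant tensor $\sum Y_j\otimes u_j\in\mathfrak g\otimes U(\mathfrak g)$. The operator $h=\sum\iota_{Y_j}L_{u_j}$ is $G$-invariant, so it descends to $X$, and $dh+hd=L_z$. Write $h=h'+h''$, with types $(-1,0)$ and $(0,-1)$. Comparing types gives the graded commutators
$$[\bar\partial,h']=0,\qquad[\partial,h']+[\bar\partial,h'']=L_z .$$
So $L_z$ acts as zero on $E_2$, and $E_2(\pi)=0$. Summing over $\pi$ by (3) proves the theorem. $\square$

Let $M'$ be the closed span of the $\pi$ whose infinitesimal character is not $\rho$.

**Corollary 4.** *(a) $H^m(Q(M'))=0$ for $m<2\nu$.*

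*(b) For $\pi\cong\pi_\xi$, the group $H^m(A(\pi))$ vanishes unless $m\in R+2\mathbb Z_{\ge0}$, and $H^R(A(\pi))$ is a line. For every $m$, it maps onto $H^m((A/J')(\pi))$ and onto $H^m((A/J'')(\pi))$. For $m=R$, the first map is bijective if $a\le\nu$, and the second is bijective if $b\le\nu$.*

*Proof.* (a) The proof of Theorem D shows that $A(M')$ is acyclic. So is $(A/J')(M')$, because $\mathcal Q^p$ is a sum of bundles $\mathcal U_w$. By conjugation, so is $(A/J'')(M')$. Apply (1).

(b) The first assertion follows from Proposition 3. The composition factors $U_w$ of $\mathcal I$ are those with $w$ non-horizontal. So $J'(\pi)$ also has cohomology only in degrees $\equiv R\pmod 2$, as does $(A/J')(\pi)$. This gives surjectivity. If $a\le\nu$, the element $w$ of Proposition 3(b) is horizontal, so $H^R(J'(\pi))=0$. Conjugation gives the statements for $J''$. $\square$

## 6. Proof of Theorem A

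Call $\pi$ *good* if $\pi\cong\pi_\xi$ for some $\xi\in\mathfrak k_0$.

**Proposition 5.** *Let $\pi\cong\pi_\xi$ with $\xi\in\mathfrak k_0$. Then $Q(\pi)$ is finite-dimensional, and $Q^{p,q}(\pi)=0$ unless $q-p=\tau_\xi(\mathsf E)$. In particular, $d_Q=0$ on $Q(\pi)$ in all degrees.*

*Proof.* An element of $Q^{p,q}(\pi)$ is a $V$-map $\phi:P\to\pi$ with values in the smooth vectors. Here $P$ is a $V$-submodule of $\Lambda^p\mathfrak g_{-1}\otimes\Lambda^q\mathfrak g_1\subset\Lambda\mathfrak p$. All eigenvalues of $\xi$ on $\Lambda\mathfrak p$ are at most $\tau_\xi(\xi)$.

A $K$-type of highest weight $\tau$ is isotypic under the ideal $\mathfrak k_0$. Since $\xi\in\mathfrak k_0$, the eigenvalue $\tau(\xi)$ occurs in each of its nonzero $\mathfrak k_0$-submodules. The map $\phi$ is $\mathfrak k_0$-equivariant, because $\mathfrak k_0\subset\mathfrak g_0$. By (5), $\phi$ therefore takes values in the single $K$-type $F$ of highest weight $\tau_\xi$. This proves finite-dimensionality.

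Reflections in the roots of $\mathfrak k_1$ fix $\xi$, so they fix $\tau_\xi$. Hence $\mathfrak k_1$ acts trivially on $F$, and $F$ is irreducible under $\mathfrak k_0$. Since $\mathsf E$ commutes with $\mathfrak k_0$, it acts on $F$ by the scalar $\tau_\xi(\mathsf E)$. On $P$ it acts by $q-p$, so $\phi=0$ unless these numbers agree. Finally, $\partial$ and $\bar\partial$ both change $q-p$, so both vanish on $Q(\pi)$. $\square$

Let $M_g$ be the sum of the good $\pi$, which is a finite sum. Let $m\le m_0$. We claim that
$$H^m(Q(M_g^\perp))=0.\tag{7}$$
By Corollary 4(a), it suffices to treat the finitely many $\pi\cong\pi_\xi$ with $\xi\notin\mathfrak k_0$. For these, $R\ge\mu>m$. By (1) and Corollary 4(b), $H^m(Q(\pi))$ is the kernel of
$$H^{m+1}(A(\pi))\to H^{m+1}((A/J')(\pi))\oplus H^{m+1}((A/J'')(\pi)).$$
If $m+1<R$, the source is zero. If $m+1=R$, then $a+b\le R\le2\nu$ by Proposition 3(c). So $a\le\nu$ or $b\le\nu$, and the map is injective by Corollary 4(b). This proves (7).

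*Part 1.* The projection $Q\to Q(M_g)$ and the inclusion $Q(M_g)\to Q$ are maps of double complexes, and $Q(M_g)$ has zero differential. By (7) they identify
$$H^m_J(X)=Q^m(M_g),\qquad H_J^{p,q}=Q^{p,q}(M_g)\quad(p+q=m).$$
This is the Hodge decomposition.

If $\pi$ is good and $Q^m(\pi)\ne0$, then $m\equiv\tau_\xi(\mathsf E)\equiv R\pmod2$, because noncompact roots have odd degree. So $H^{m+1}(A(\pi))=0$. Then (1) and Corollary 4(b) show that $H^m(A(\pi))\to H^m(Q(\pi))$ is onto.

*Part 2.* For an invariant metric, $Q(M_g)$ is orthogonal to $Q(M_g^\perp)$, which contains the image of $d_Q$. So every element of $Q^m(M_g)$ is harmonic. Harmonic forms inject into cohomology, so there are no others.

*Part 3.* For $q<\nu$, Lemma 1(a) gives $H^q(X,\mathcal Q^p)\cong H^q(Q^{p,\bullet},\bar\partial)$, compatibly with the decomposition of $L^2(\Gamma\backslash G)$. Since $p+q<\mu$, Proposition 3(a) shows that only $M_g$ contributes to the left side. Its contribution to the right side is $Q^{p,q}(M_g)$.

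*Part 4.* The component of $\mathsf E$ in $\mathfrak k_0$ is central in $\mathfrak k$. If there is no centre, then $\mathsf E\in\mathfrak k_1$, and $\tau_\xi(\mathsf E)=0$ for all $\xi\in\mathfrak k_0$. $\square$

## 7. Proof of Theorem B

Here $G$ is $\mathrm{Sp}(2g,\mathbb R)$ or a connected orthogonal group. Let $\epsilon_i$ be the weights of the standard representation. Exactly $h_d=h^{n/2+d,\,n/2-d}$ of them have degree $d$. The roots are the nonzero differences $\epsilon_i-\epsilon_j$, where $\epsilon_j=-\epsilon_i$ is excluded in the orthogonal case. Put $h=\min_{|d|<n/2}h_d$.

**The value of $\nu$.** A root $\epsilon_i-\epsilon_j$ of degree 2 has $\epsilon_i+\epsilon_j\ne0$. Each $\epsilon_k$ of the intermediate degree therefore gives a different decomposition $(\epsilon_i-\epsilon_k)+(\epsilon_k-\epsilon_j)$. Lemma 2(c) gives $\nu\ge h$.

Conversely, choose $0\le d<n/2$ with $h_d=h$, taking $d\ne0$ if possible. There are weights $\epsilon_i,\epsilon_j$ of degrees $d+1,d-1$ with $\epsilon_i+\epsilon_j\ne0$. Indeed, this could fail only for $d=0$ and $h_1=1$, which our hypotheses and the choice of $d$ exclude.

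Let $\xi$ have $\epsilon_i$-coordinate $-1$ and all other coordinates zero. Then $N(\xi)$ contains $\epsilon_i-\epsilon_j$ and at most $h_d$ roots of degree 1. Lemma 2(a) gives $\nu\le h$.

**The value of $m_0$.** The group $G$ is simple, so $R(\xi)\ge\operatorname{rank}_{\mathbb R}G$ for all $\xi\neq0$ [VZ, §8]. If $n\ge5$, the real rank is at least $2\nu$. If $n=3$ it is $h^{3,0}+h^{2,1}$. If $n=4$ it is $\min(2h^{4,0}+h^{2,2},\,2h^{3,1})$. So $\mu\ge2\nu$ except in the three cases below.

In each of these cases, let $\xi$ be the $\Phi_c^+$-dominant coordinate vector dual to a weight of the indicated degree. It does not lie in $\mathfrak k_0$. Counting the noncompact roots that involve this weight gives:

| Case | Degree | $R$ | $(a,b)$ |
|---|---|---|---|
| $n=2$ | $1$ | $h^{1,1}$ | $(0,0)$ |
| $n=3$, $h^{3,0}<h^{2,1}$ | $3/2$ | $h^{3,0}+h^{2,1}$ | $(0,h^{3,0})$ |
| $n=4$, $2h^{4,0}+h^{2,2}<2\nu$ | $1$ | $2h^{4,0}+h^{2,2}$ | $(h^{4,0},h^{4,0})$ |

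For even $n$ we have $\xi^*=\xi$. For $n=3$, the element $-\xi^*$ is dual to a weight of degree $-1/2$. In the first row $R=\nu$, and in the other two $R$ is the real rank. So $\mu=R$ in each case, which proves the table in Theorem B. In all three cases,
$$R=m_0+1<2\nu,\qquad a<\nu,\qquad b<\nu,\qquad a+b<R.\tag{8}$$

**Failure in degree $R$.** We use two known results on the occurrence of these representations $\pi_\xi$.

- For $\mathrm{SO}_0(2k,l)$ with $k\ge2$ and $2k+l\ge7$, the module with Levi subgroup $\mathrm{SO}(2)\times\mathrm{SO}_0(2k-2,l)$ occurs in $L^2(\Gamma\backslash G)$ for some cocompact arithmetic $\Gamma$. This is due to Li [Li]; see also [CM, §§1, 3.1].
- For $\mathrm{Sp}(2g,\mathbb R)$, the modules carrying holomorphic and antiholomorphic $g$-forms occur for some cocompact arithmetic $\Gamma$ [An; Li].

After passing to a subgroup of finite index, $\Gamma$ is torsion-free. Let $\pi\cong\pi_\xi$ be a summand of $L^2(\Gamma\backslash G)$.

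By (8) and Corollary 4(b), $H^{R+1}(A(\pi))=0$. Moreover, the line $H^R(A(\pi))$ maps isomorphically to both $H^R((A/J')(\pi))$ and $H^R((A/J'')(\pi))$. By (1), $H^R(Q(\pi))$ is a line.

Suppose that the $H_J^{p,q}$ span $H^R_J(X)$. Projecting to $Q(\pi)$ gives a closed, non-exact $\alpha\in Q^{p,q}(\pi)$ with $p+q=R$. We claim that
$$q<\nu\ \Longrightarrow\ p\le a.\tag{9}$$
Let $F^p$ denote the part of holomorphic degree $\ge p$. By Lemma 1(a), the kernel of $F^p(A/J')(\pi)\to F^pQ(\pi)$ has no cohomology in degrees $\le p+\nu$. If $q<\nu$, this includes degree $R+1$. So the class of $\alpha$ lifts to a nonzero class in $H^R(F^p(A/J')(\pi))$. By Proposition 3(b), that group vanishes for $p>a$. This proves (9). By conjugation, $p<\nu$ implies $q\le b$.

Since $p+q<2\nu$, one of $p,q$ is less than $\nu$. Since $a,b<\nu$, the two implications then give both $p\le a$ and $q\le b$. Hence $R\le a+b$, which contradicts (8). $\square$

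## References

[An] G. Anderson, *Theta functions and holomorphic differential forms on compact quotients of bounded symmetric domains*, Duke Math. J. 50 (1983).

[AMY] I. Androulidakis, O. Mohsen, R. Yuncken, *A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer–Nourrigat conjecture*, arXiv:2201.12060.

[CGG] J. Carlson, M. Green, P. Griffiths, *Variations of Hodge structure considered as an exterior differential system: old and new results*, SIGMA 5 (2009), 087.

[CM] M. Cossutta, S. Marshall, *Theta lifting and cohomology growth in p-adic towers*, arXiv:1106.2765.

[CO] W. Casselman, M. S. Osborne, *The n-cohomology of representations with an infinitesimal character*, Compositio Math. 31 (1975).

[CT] J. Carlson, D. Toledo, *Compact quotients of non-classical domains are not Kähler*, Contemp. Math. 608 (2014).

[DH] S. Dave, S. Haller, *Graded hypoellipticity of BGG sequences*, Ann. Global Anal. Geom. 62 (2022); arXiv:1705.01659.

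[DM] J. Daniel, X. Ma, *Characteristic Laplacian in sub-Riemannian geometry*, arXiv:1304.4808.

[Fa] G. Faltings, *On the cohomology of locally symmetric Hermitian spaces*, Lecture Notes in Math. 1029 (1983).

[GGK1] M. Green, P. Griffiths, M. Kerr, *Mumford–Tate domains*, Boll. Unione Mat. Ital. (9) 3 (2010).

[GGK2] M. Green, P. Griffiths, M. Kerr, *Hodge Theory, Complex Geometry, and Representation Theory*, CBMS 118, AMS, 2013.

[Kob] T. Kobayashi, *Discrete decomposability of the restriction of $A_{\mathfrak q}(\lambda)$ with respect to reductive subgroups and its applications*, Invent. Math. 117 (1994).

[Kos] B. Kostant, *Lie algebra cohomology and the generalized Borel–Weil theorem*, Ann. of Math. 74 (1961).

[Li] J.-S. Li, *Non-vanishing theorems for the cohomology of certain arithmetic quotients*, J. reine angew. Math. 428 (1992), 177–217.

[Ro1] C. Robles, *Schubert varieties as variations of Hodge structure*, Selecta Math. 20 (2014).

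[Ro2] C. Robles, *Characteristic cohomology of the infinitesimal period relation*, Asian J. Math. 20 (2016); arXiv:1310.8154.

[Ru] M. Rumin, *Differential geometry on C-C spaces and application to the Novikov–Shubin numbers of nilpotent Lie groups*, C. R. Acad. Sci. Paris 329 (1999).

[Sch] W. Schmid, *$L^2$-cohomology and the discrete series*, Ann. of Math. 103 (1976).

[Sh] M. Shubin, *Pseudodifferential Operators and Spectral Theory*, 2nd ed., Springer, 2001.

[SR] S. Salamanca-Riba, *On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case*, Duke Math. J. 96 (1999).

[SW] U. Semmelmann, G. Weingart, *Vanishing theorems for quaternionic Kähler manifolds*, J. reine angew. Math. 544 (2002).

[VZ] D. Vogan, G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. 53 (1984).

[Wi] F. Williams, *Discrete series multiplicities in $L^2(\Gamma\backslash G)$. II*, Amer. J. Math. 107 (1985).
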